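\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}

\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\F{\mathcal F}
\newcommand\D{\mathcal D}
\newcommand\Q{\mathcal Q}
\newcommand\dd{\,\mathrm d}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\tn[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\newcommand\ip[2]{\langle#1,#2\rangle}
\newcommand\jb[1]{\langle#1\rangle}
\newcommand\wick[1]{\mathopen{:}#1\mathclose{:}}
\newcommand\db{\bar\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
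\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sgn{sgn}

\title[Self-Adjointness of Wick Powers in Four Dimensions]{Self-Adjointness of Wick Powers\\ of the Free Field in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fourth Wick power of the free scalar field on four-dimensional Minkowski space is essentially self-adjoint on the Wightman domain, for a dense cone of non-negative test functions of compact support.
The cone contains the usual bump functions, and the mass may vanish.
For this we establish a lower bound for the smeared fourth power which is sublinear in the energy.
Finally, we show that the third Wick power is not essentially self-adjoint for some test functions in the same cone.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Wick powers $\wick{\phi^n}$ of a free field are the simplest non-linear local quantities of quantum field theory, and the interaction terms of perturbation theory are built from them.
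Wightman and G\aa rding \cite{WG} showed that smearing with a real test function $f$ on spacetime turns them into symmetric operators $\wick{\phi^n}(f)$.
This alone does not make them observables.
A symmetric operator determines a spectral measure and a unitary group without further choices only if it is essentially self-adjoint.
For $n\le2$ this property has been known since the 1960s.
To the best of our knowledge, it has remained undecided for all higher powers in four spacetime dimensions, including the interaction term $\wick{\phi^4}$.

We approach the question with the idea that Bauer, van Luijk, Stottmeister and Werner \cite{BLSW} developed for Toeplitz operators with finitely many degrees of freedom.
They turn an estimate which makes the classical flow complete into a bound on the commutator with the harmonic oscillator.
The commutator is the derivative of the symbol along the oscillator flow, inequalities between symbols are transferred to operators by positivity, and second-order Taylor remainders are bounded operators.

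A free field is an oscillator with infinitely many modes, and the classical estimate is easy to find.
On the space of solutions $u$ of the Klein-Gordon equation consider the Hamiltonian function $W(u)=\int fu^4$.
Along its flow the free energy $H(u)$ changes at the rate $\abs{\int(\partial_tf)u^4}$.
This is of order $H^2$, which would allow an escape to infinity in finite time.
But if $f$ is a high even power of a smooth function, then $\abs{\partial_tf}\le Mf+CM^{-N}$ for all $M\geq1$, with $N$ large.
The rate is then at most $MW+CM^{-N}H^2$.
Since $W$ is conserved, the choice $M=H^{1/N}$ excludes the escape.
We show that the quantum theory behaves in the same way.

\begin{thm}\label{thm:main}
Let $\phi$ be the free hermitian scalar field of mass $m\ge0$ on four-dimensional Minkowski space.
Let $f$ be a finite sum of functions $h^{56}$ with $h\in C_c^\infty(\RR^4;\RR)$.
Then $\wick{\phi^4}(f)$ is essentially self-adjoint on the Wightman domain.
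\end{thm}

The exponent $56$ is not optimized.
The admissible $f$ include the standard bump functions, are dense among the non-negative test functions, and span all test functions (Remark~\ref{rem:cone}).
We do not treat every non-negative $f$.

The classical argument uses that $\int fu^4\geq0$ for $f\ge0$, and Wick ordering destroys this positivity.
Recovering enough of it is the main part of the proof.
In Section~\ref{sec:lower} we show that $\wick{\phi^4}(g^4)\ge-CE^{19/20}\log E$ on states of energy at most $E$.
What matters is that the exponent is less than one.

Previous work on the problem concerns squares or low dimensions.
The Wick square was treated by Langerholc and Schroer \cite{LS}, and on curved spacetimes by Sanders \cite{San}.
In two dimensions the Wick powers of the massive field at a fixed time are multiplication operators, which gives their self-adjointness \cite{GJ}.
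In four dimensions one has to smear in time as well, and this commutative structure is lost.
Deficiency indices of Wick polynomials in a massless two-dimensional theory were studied by Rabsztyn \cite{Rab}.
Carpi, Tanimoto and Weiner \cite{CTW} obtain self-adjointness for certain chiral fields without linear energy bounds, also for test functions which are powers of non-negative functions.
Lower bounds for quantized squares are known as quantum inequalities.
The frequency splitting of Fewster \cite{Fe}, which Bostelmann and Fewster \cite{BF} extended to composite fields, gives the bound $-CE$ in our situation (Lemma~\ref{lem:holder}).
That bound is not enough for the argument above.

Section~\ref{sec:examples} contains examples and applications.
In particular, we prove there that Theorem~\ref{thm:main} is false for $\wick{\phi^3}$.
So the question whether all smeared Wick powers are essentially self-adjoint has a negative answer.

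\section{Notation}\label{sec:notation}

We write $x=(t,\mathbf x)$ and $P=(P_0,\mathbf P)$ for vectors in $\RR^4$, and $P\cdot x=P_0t-\mathbf P\mathbf x$.
The Euclidean norm is $\abs P$, and $\jb P=(1+\abs P^2)^{1/2}$.
The letters $k,q$ denote points $k=(\omega,\mathbf k)$ of the mass shell, where $\omega=(m^2+\mathbf k^2)^{1/2}$, and $\mathrm dk=\mathrm d^3\mathbf k$.
Our Fourier convention is $U(x)=\int\hat U(P)e^{-iP\cdot x}\dd P$, and $\mu(D)$ multiplies $\hat U(P)$ by $\mu(P)$.
We put
\[
 U_+=1_{\{P_0>0\}}(D)\,U,\qquad \widetilde U=-i\sgn(D_0)\,U,\qquad w(P)=\jb P^{-10}.
\]
The symbol $\lesssim$ denotes an inequality up to a constant which is independent of the energy $E$ and of the state.
For example, $w*w\lesssim w$.
Integrals without a differential are over $x\in\RR^4$.

Let $\F$ be the symmetric Fock space over $L^2(\RR^3)$, with vacuum $\Omega$.
The field and its Hamiltonian are
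\[
 \phi(x)=(2\pi)^{-3/2}\int\bigl(e^{-ik\cdot x}a(k)+e^{ik\cdot x}a^*(k)\bigr)\frac{\mathrm dk}{\sqrt{2\omega}},
 \qquad H=\int\omega\,a^*(k)a(k)\dd k .
\]
The \emph{Wightman domain} is the span of the vectors $\phi(j_1)\cdots\phi(j_r)\Omega$ with $j_i\in C_c^\infty(\RR^4)$.
Let $\Pi_E$ be the spectral projection of $H$ onto $[0,E]$, and let $\F_E$ be the dense subspace of finite-particle vectors in $\Pi_E\F$.
For $\psi\in\F_E$ we have $a(k)\psi=0$ if $\omega>E$, and
\begin{equation}\label{eq:number}
 \int\omega_1\cdots\omega_r\,\norm{a(k_1)\cdots a(k_r)\psi}^2\dd k_1\cdots\mathrm dk_r\le\ip{H^r\psi}\psi\le E^r\norm\psi^2 .
\end{equation}

A \emph{symbol} is a polynomial $T$ in commuting variables $a(k)$, $\bar a(k)$ with square integrable kernels.
Its \emph{Wick quantization} $\wick T$ is obtained by replacing $\bar a$ with $a^*$ and placing all creation operators on the left.
In the Segal-Bargmann picture $T$ is the Berezin transform of $\wick T$.
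We omit the colons if $T$ has degree at most one, and we write $\db_kT=\delta T/\delta\bar a(k)$.

\section{Smooth Vectors}\label{sec:smooth}

The Fr\'echet space $\D=\bigcap_ND(H^N)$ will be our invariant domain.
Let $W$ be a sesquilinear form on $\bigcup_E\Pi_E\F$.
Its derivative along the oscillator flow is the form $W'=i[H,W]$, and $W^{(j)}$ denotes the higher derivatives.
We say that $W$ has \emph{order} $n$ if
\[
 \norm{\Pi_EW^{(j)}\Pi_E}\le C_jE^n\qquad\text{for all }j\ge0,\ E\ge1 .
\]

\begin{lem}\label{lem:order}
Let $W$ have order $n$.
Then $\sup_{E\geq 1}\norm{H^N(1-\Pi_{2E})W\Pi_E}<\infty$ for every $N\geq0$, and $W$ is the form of a continuous operator on $\D$.
\end{lem}

\begin{proof}
For $R\ge2E$ put $T=(\Pi_{2R}-\Pi_R)W\Pi_E$.
Then $T=\int_0^\infty e^{-sH}[H,T]e^{sH}\dd s$, so $\norm T\le2R^{-1}\norm{T'}$.
Iteration gives $\norm T\lesssim R^{n-j}$ for each $j$.
Summing over $R=2^lE$ proves the first claim.
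It follows that $\norm{H^NW\Pi_E}\lesssim E^{N+n}$, and a dyadic decomposition of the spectrum of $H$ gives the second claim.
\end{proof}

The annihilation part of $\phi(x)$ leaves $\F_E$ invariant.
Its norm there is $\lesssim E$, by \eqref{eq:number} and $\int_{\omega\le E}\omega^{-2}\dd k\lesssim E$.
Since
\begin{equation}\label{eq:derivative}
 \bigl(\wick{\phi^n}(f)\bigr)'=-\wick{\phi^n}(\partial_tf),
\end{equation}
the form $\wick{\phi^n}(f)=\int f(x)\,\wick{\phi(x)^n}\dd x$ has order $n$ for $f\in C_c^\infty$.
The associated operator on $\D$ is the usual Wick power.
The Wightman domain is contained in $\D$, dense in $\F$ and invariant under $e^{itH}$.
Hence it is a core for every power of $H$ \cite[Lem.~2.1]{Ch}.
So a Wick power has the same closure on both domains, and we may work on $\D$.

We will need that $\wick{\phi^4}(f)$ has in fact order $2$, and we need this for a larger class of linear expressions than $\phi$.
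Fix $E\ge2$.
A \emph{field} is a family of real linear symbols $B(x)$, $x\in\RR^4$, of the form
\[
 \hat B(P)=\hat B^-(P)+\overline{\hat B^-(-P)},\qquad
 \hat B^-(P)=\int_{\omega\le E}b(P,k)\,a(k)\,\frac{\mathrm dk}{\sqrt\omega},
\]
for which the norms
\[
 [B]_s=\sup_{P,k}\frac{\abs{b(P,k)}}{\jb k^s\,w(P-k)},\qquad s\in\{0,\tfrac12\},
\]
are finite.
The basic example is $g\phi$ with the modes $\omega>E$ removed, where $b(P,k)$ is a constant multiple of $\hat g(P-k)$.
If $\mu$ is bounded and $\mu(-P)=\overline{\mu(P)}$, then $\mu(D)B$ is the field with kernel $\mu b$.

For a unit vector $\psi\in\F_E$ and a symbol $T$ we write
\[
 \EE\,T=\ip{\wick T\psi}\psi .
\]
The functional $\EE$ is linear and real, but it is not positive.
For fixed $E$ the kernels $b$ are $O(w(P))$ uniformly in $k$.
Thus the kernels of all symbols below are given by absolutely convergent integrals, and $\EE$ may be interchanged with these integrals.

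\begin{prop}\label{prop:crude}
For every field $B$ we have $\abs{\EE\int B^4}\lesssim[B]_{1/2}^4E^2$.
Moreover, $\wick{\phi^4}(f)$ has order $2$ for every $f\in C_c^\infty(\RR^4)$.
\end{prop}

\begin{proof}
Let $[B]_{1/2}=1$.
Consider the measure $\mathrm d\sigma=\jb k\omega^{-2}\dd k$ on the mass shell and the functions
\[
 v_r(k_1,\dots,k_r)=\norm{a(k_1)\cdots a(k_r)\psi}\prod_i\omega_i^{3/2}\jb{k_i}^{-1/2}.
\]
By \eqref{eq:number}, $v_r$ has norm at most $E^{r/2}$ in $L^2(\sigma^{\otimes r})$.
As $w*w\lesssim w$, the terms of $\EE\int B^4$ with $r$ annihilation operators are bounded by a multiple of
\begin{equation}\label{eq:schur}
 \iint w\Bigl(\sum q_i-\sum k_i\Bigr)\,v_{4-r}(q)\,v_r(k)\dd\sigma^{\otimes(4-r)}(q)\dd\sigma^{\otimes r}(k).
\end{equation}
It remains to show that this kernel is bounded between the $L^2$-spaces, and by symmetry we may take $r\geq2$.

Let $\sigma_0=\mathrm d^3\mathbf k/\abs{\mathbf k}$ on the forward light cone.
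By Lorentz invariance and homogeneity, the convolution power $\sigma_0^{*r}$, $r\ge2$, has the density $c_r(P\cdot P)^{r-2}$ on the solid forward cone.
We have $w*\sigma\lesssim w*\sigma_0$, because $0\le\omega-\abs{\mathbf k}\le m$, the densities are comparable for $\abs{\mathbf k}\ge1$, and $\sigma$ is locally finite.
By induction $w*\sigma^{*r}\lesssim w*\sigma_0^{*r}$.
Therefore
\[
 w*\sigma^{*2}(P)\lesssim1,\qquad w*\sigma^{*3}(q)\lesssim\jb q,\qquad\int w(P-q)\jb q\dd\sigma(q)\lesssim1 .
\]
In the second estimate $q$ is on the mass shell, and we used $\abs{(q-\xi)\cdot(q-\xi)}\lesssim\jb q\jb\xi^2$.
The third follows from $\jb q^2\omega^{-2}\lesssim1+\abs{\mathbf q}^{-2}$.
Schur's test now settles $r=2$ by the first estimate and $r=3$ by the other two.
For $r=4$ the kernel is square integrable, since $\sigma\{\omega\le R\}\lesssim R^2$ for $R\geq1$.

The terms of $\ip{\wick{\phi^4}(f)\psi}\psi$ are also bounded by \eqref{eq:schur}, because $\abs{\hat f}\lesssim w$.
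Together with \eqref{eq:derivative} this proves the second claim.
\end{proof}

\section{A Sublinear Lower Bound}\label{sec:lower}

The aim of this section is the following substitute for the positivity of $\int g^4u^4$.

\begin{thm}\label{thm:lower}
Let $K\subset\RR^4$ be compact.
There is a constant $C$, depending only on $K$ and $m$, such that
\[
 \ip{\wick{\phi^4}(g^4)\psi}\psi\ge-C\,\norm g_{C^{13}}^4\,E^{19/20}\log E
\]
for all real $g\in C^{13}(\RR^4)$ supported in $K$, all $E\ge2$ and all unit vectors $\psi\in\F_E$.
\end{thm}

We keep $E$ and $\psi$ fixed.
For a complex linear symbol $Y$ put $v_Y=\norm{Y\Omega}^2=\int\abs{\db_kY}^2\dd k$.
The canonical commutation relations give
\begin{equation}\label{eq:linear}
 \norm{Y\psi}^2=\EE\abs Y^2+v_Y .
\end{equation}
The first lemma measures the loss of positivity in the next degree.

\begin{lem}\label{lem:wick}
If $T$ is a complex symbol of degree at most two, then
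\[
 \EE\abs T^2\ge-\int\norm{(\db_kT)\psi}^2\dd k .
\]
\end{lem}

\begin{proof}
Put $c=\iint\abs{\db_k\db_qT}^2\dd k\dd q$.
By Wick's theorem,
\[
 \norm{\wick T\psi}^2=\EE\abs T^2+\int\EE\abs{\db_kT}^2\dd k+\frac c2
 =\EE\abs T^2+\int\norm{(\db_kT)\psi}^2\dd k-\frac c2 .\qedhere
\]
\end{proof}

To use this we need two estimates for linear symbols.
Put $Z(\tau)=\jb\tau^2$ for $\tau\ge0$ and $Z(\tau)=\jb\tau^{-4}$ for $\tau<0$.

\begin{lem}\label{lem:linear}
Let $B$ be a field with $[B]_0\le1$.
\begin{enumerate}[(a)]
\item We have $\int Z(P_0)\norm{\hat B(P)\psi}^2\dd P\lesssim E$.
\item Let $Y=\mu(D)B$ with a bounded complex function $\mu$. Then
\[
 \sup_xv_{Y(x)}+\int v_{Y(x)}\dd x\lesssim\int_{\omega\le E}\int\abs{\mu(P)}^2w(P+k)\dd P\,\frac{\mathrm dk}\omega .
\]
The right-hand side is $\lesssim1$ if $\mu$ vanishes for $P_0<0$ and $\abs{\mu(P)}\le\jb P$.
\end{enumerate}
\end{lem}

\begin{proof}
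(a) Since $\int w(P-k)\omega^{-2}\dd k\lesssim\jb P^{-2}$, the Cauchy-Schwarz inequality gives
\[
 \jb P^2\norm{\hat B^-(P)\psi}^2\lesssim\int w(P-k)\,\omega\,\norm{a(k)\psi}^2\dd k .
\]
The integral of this over $P$ is $\lesssim E$.
For the creation part we have
\[
 \norm{\hat B^-(-P)^*\psi}^2\le\norm{\hat B^-(-P)\psi}^2+\int w(P+k)^2\,\frac{\mathrm dk}\omega .
\]
The first term was just estimated.
For the second, distinguish $\abs{P+k}\le\omega/2$ from its complement to get $\int Z(P_0)w(P+k)^2\dd P\lesssim\jb\omega^{-4}$.
This is integrable against $\mathrm dk/\omega$.

(b) The Fourier transform of $x\mapsto\db_kY(x)$ is bounded by $\omega^{-1/2}\abs{\mu(P)}w(P+k)$.
The first claim follows from the Cauchy-Schwarz inequality and Plancherel's theorem.
If $P_0\ge0$, then $\abs{P+k}\ge\omega$ and $\abs P\lesssim\abs{P+k}$.
In the special case the inner integral is therefore $\lesssim\int_{\abs\xi\ge\omega}\jb\xi^{-8}\dd\xi\lesssim\jb\omega^{-4}$.
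\end{proof}

The quantity
\[
 \tn B=\Bigl(\Bigl\lvert\EE\int B^4\Bigr\rvert+E\,[B]_0^4\Bigr)^{1/4}
\]
plays the role of the $L^4$-norm of a field.
Part (a) of the next lemma uses the frequency splitting of \cite{Fe,BF}.
Part (c) is the classical argument of M.~Riesz for conjugate functions.

\begin{lem}\label{lem:holder}
Let $B,B_1,\dots,B_4$ be fields.
\begin{enumerate}[(a)]
\item Let $[B_i]_0\le1$ and $S=B_1B_2+B_3B_4+\zeta$ with $\zeta\in C_c^\infty(\RR^4;\RR)$. Then $\EE\int S^2\ge-CE$, where $C$ depends only on $m$.
\item $\abs{\EE\int B_1B_2B_3B_4}\lesssim\tn{B_1}\,\tn{B_2}\,\tn{B_3}\,\tn{B_4}$.
\item $\tn{\widetilde B}\lesssim\tn B$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $S$ is real, $\int S^2=2\int\abs{S_+}^2$.
We apply Lemma~\ref{lem:wick} to $S_+(x)$.
The symbol $\db_kS_+$ is a sum of four terms like $((\db_kB_1)B_2)_+$.
By Plancherel's theorem and the Cauchy-Schwarz inequality,
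\[
 \int\bigl\lVert((\db_kB_1)B_2)_+\psi\bigr\rVert^2
 \lesssim\frac1\omega\int\Bigl(\int_{P_0'>0}w(P'+k-P)\dd P'\Bigr)\norm{\hat B_2(P)\psi}^2\dd P .
\]
The inner integral is $\lesssim\jb{\max(\omega-P_0,0)}^{-6}$.
Its integral against $\mathrm dk/\omega$ is thus $\lesssim Z(P_0)$, and Lemma~\ref{lem:linear}(a) applies.

(b) By homogeneity we may assume $\tn{B_i}^4=E$, so that $[B_i]_0\le1$.
The claim follows from (a) and the identity
\[
 \sum_iB_i^4\pm4B_1B_2B_3B_4=(B_1^2-B_2^2)^2+(B_3^2-B_4^2)^2+2(B_1B_2\pm B_3B_4)^2 .
\]

(c) The function $B+i\widetilde B=2B_+$ has only positive frequencies, so $\int(B+i\widetilde B)^4=0$.
Hence $\int\widetilde B^4=6\int B^2\widetilde B^2-\int B^4$.
As $[\widetilde B]_0=[B]_0$, part (b) gives $\tn{\widetilde B}^4\lesssim\tn B^2\tn{\widetilde B}^2+\tn B^4$.
\end{proof}

The loss $CE$ in (a) arises because a particle of energy $\omega$ is contracted with modes of energy up to $\omega$ in all directions.
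We now write the quartic integral as a different sum of squares.
Each square will either consist essentially of annihilation operators, or involve high frequencies only from a narrow range of directions.

Let $0<\beta\le1$ and put
\[
 \Gamma_r=\{P:P_0>0,\ \abs{\mathbf P}\le P_0+r\beta^{-1/2}\}.
\]
Let $A$ be a function whose Fourier transform is $O(w)$ and vanishes outside $\Gamma_1$.
Then the Fourier transform of $A^2$ vanishes outside $\Gamma_2$.
For a real function $\mu$ which is bounded on $\Gamma_2$ define
\[
 \Q[\mu]=6\int\bar A^2\,\mu(D)(A^2)+8\Re\int\bar A^3\,\mu(D)A .
\]
We use the timelike vectors $y_*=(2\beta,\mathbf 0)$ and $y=(\beta+\lambda,\beta\mathbf n)$, where $\lambda>0$ and $\mathbf n\in S^2$.
For any of them put
\[
 A_y=e^{-y\cdot D}A,\qquad\Phi_y=A_y+\bar A_y .
\]
Note that $y\cdot P\ge\lambda P_0-1$ on $\Gamma_1$.
Finally, let $s(r)=\sinh(r)/r$ and
\[
 F(P)=e^{-4\beta P_0}+\bigl(1-e^{-4\beta P_0}\bigr)\frac{s(2\beta\abs{\mathbf P})}{s(2\beta P_0)} .
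\]
This function equals $1$ on the light cone and is at most $1$ inside.
More precisely, $0\le(\log s)'\le1$ implies
\begin{equation}\label{eq:F}
 0\le F\le e^{4\sqrt\beta}\ \text{ on }\Gamma_2,\qquad
 \abs{1-F}\lesssim\beta\min(1,\beta P_0)\,\bigl\lvert P_0-\abs{\mathbf P}\bigr\rvert\ \text{ on }\Gamma_1 .
\end{equation}

\begin{lem}\label{lem:identity}
Let $\mathrm d\mathbf n$ be the normalized measure on $S^2$. Then $\Q[1]=\int(A+\bar A)^4$ and
\[
 \Q[F]=\int\Phi_{y_*}^4+96\beta\int_0^\infty\!\!\int_{S^2}\Bigl(\int\abs{\Phi_y\,\partial_tA_y}^2\Bigr)\dd\mathbf n\dd\lambda .
\]
\end{lem}

\begin{proof}
We have $\int A_y^4=0$ and $(A_y)^r=e^{-y\cdot D}(A^r)$.
Expanding the fourth power gives $\int\Phi_y^4=\Q[e^{-2y\cdot P}]$, and the same computation for $y=0$ gives the first claim.
Next,
\begin{align*}
 \int\abs{\Phi_y\,\partial_tA_y}^2
 &=\frac12\int\abs{\partial_t(A_y^2)}^2+\frac23\Re\int\partial_t(\bar A_y^3)\,\partial_tA_y\\
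 &=\frac1{12}\Q[P_0^2e^{-2y\cdot P}] .
\end{align*}
The spherical mean of $e^{2\beta\mathbf n\mathbf P}$ is $s(2\beta\abs{\mathbf P})$, and therefore
\begin{equation}\label{eq:mean}
 8\beta P_0^2\int_{S^2}e^{-2y\cdot P}\dd\mathbf n=2P_0e^{-2\lambda P_0}\bigl(F(P)-e^{-2y_*\cdot P}\bigr).
\end{equation}
Integration over $\lambda$ finishes the proof.
\end{proof}

The lemma is a variant, on the forward tube, of the Hardy-Stein identity for harmonic functions \cite{St}.
The exponential weights were suggested by their role in sharp Strichartz inequalities \cite{BBCH,Fo}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume $\norm g_{C^{13}}=1$.
Let $\Phi$ be the field $g\phi$ with the modes $\omega>E$ removed.
Its kernel satisfies
\begin{equation}\label{eq:kernel}
 \abs{b(P,k)}\lesssim\jb{P-k}^{-3}w(P-k).
\end{equation}
The quantity to be estimated is $\EE\int\Phi^4$, and we may assume that it is negative.
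Then Lemma~\ref{lem:holder}(a) gives $\tn\Phi\lesssim E^{1/4}$.

\emph{Step 1: Quadratic quantities.}
Put $I_j=\int_{P_0>0}P_0^j\norm{\hat\Phi(P)\psi}^2\dd P$.
Choose a real $\zeta\in C_c^\infty$ with $\zeta=1$ on $K$.
Lemma~\ref{lem:holder}(a), applied to a constant multiple of $\Phi^2-E^{1/2}\zeta$, yields $\EE\int\Phi^2\le CE^{1/2}$.
By \eqref{eq:linear} and Lemma~\ref{lem:linear}(b),
\begin{equation}\label{eq:square}
 (2\pi)^4I_0=\int\norm{\Phi_+\psi}^2=\frac12\,\EE\int\Phi^2+O(1).
\end{equation}
Lemma~\ref{lem:linear}(a) gives $I_2\lesssim E$.
With $I_1^2\le I_0I_2$ we obtain
\begin{equation}\label{eq:I}
 I_0\lesssim E^{1/2},\qquad I_1\lesssim E^{3/4}.
\end{equation}

\emph{Step 2: Reduction to $\Q[F]$.}
Choose $\beta=E^{-1/5}$ and $A=1_{\Gamma_1}(D)\Phi$.
Consider the fields
\[
 \Phi^\flat=A+\bar A,\qquad R=\Phi-\Phi^\flat,\qquad\Psi=2\Re\,(1-F)(D)A .
\]
On the support of the kernel of $R$ we have $\abs{P-k}\ge\beta^{-1/2}/2$.
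So \eqref{eq:kernel} gives $[R]_{1/2}\le[R]_0\lesssim\beta^{3/2}$.
For $\Psi$ we use \eqref{eq:F} and \eqref{eq:kernel}, together with
\[
 \bigl\lvert\abs{P_0}-\abs{\mathbf P}\bigr\rvert\lesssim\jb{P-k},\qquad
 \min(1,\beta\abs{P_0})\lesssim\beta^{1/2}\jb k^{1/2}\jb{P-k}^{1/2}.
\]
This gives $[\Psi]_0\lesssim\beta$ and $[\Psi]_{1/2}\lesssim\beta^{3/2}$.
By Proposition~\ref{prop:crude},
\[
 \tn R^4+\tn\Psi^4\lesssim\beta^6E^2+\beta^4E\lesssim E^{4/5}.
\]
Expanding $(\Phi-R)^4$ and using Lemma~\ref{lem:holder}(b), we find
\[
 \EE\int\Phi^4=\EE\,\Q[1]+O(E^{19/20}),\qquad\tn{\Phi^\flat}\lesssim E^{1/4}.
\]

Put $G=(e^{4\sqrt\beta}-F)1_{\Gamma_2}$, so that $0\le G\lesssim1$.
Then
\[
 \Q[1]-\Q[F]=6\int\abs{\sqrt G(D)(A^2)}^2-6\bigl(e^{4\sqrt\beta}-1\bigr)\int\abs A^4+8\Re\int\bar A^3\,\Psi_+ .
\]
We have $2A=\Phi^\flat+i\widetilde{\Phi^\flat}$ and $2\Psi_+=\Psi+i\widetilde\Psi$.
By Lemma~\ref{lem:holder}(b) and (c), the last two terms contribute $O(\beta^{1/2}E)$ and $O(E^{3/4+1/5})$ under $\EE$.
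To the first term we apply Lemma~\ref{lem:wick}.
Since $\sqrt G(D)$ is bounded on $L^2(\RR^4;\F)$, Lemma~\ref{lem:linear}(b) gives
\[
 \EE\int\abs{\sqrt G(D)(A^2)}^2\ge-C\int v_{A(x)}\norm{A(x)\psi}^2\dd x\ge-CI_0 .
\]
Altogether,
\begin{equation}\label{eq:reduction}
 \EE\int\Phi^4\ge\EE\,\Q[F]-CE^{19/20}.
\end{equation}

\emph{Step 3: The vacuum fluctuations of $\Phi_y$.}
First let $\lambda\le1$, or let $y=y_*$.
On $\Gamma_1$ we have $y\cdot P\ge-1$, and hence
\[
 e^{-2y\cdot P}\lesssim\jb{y\cdot P}^{-4}\lesssim\jb{y\cdot k}^{-4}\jb{P-k}^4 .
\]
Applying Lemma~\ref{lem:linear}(b) to $A_y$ and to $\bar A_y$, we get
\[
 \sup_xv_{\Phi_y(x)}+\int v_{\Phi_y(x)}\dd x
 \lesssim1+\int_{\omega\le E}\jb{y\cdot k}^{-4}\frac{\mathrm dk}\omega
 \lesssim\min\Bigl(E^2,\frac1{y\cdot y}\Bigr).
\]
The bound $1/(y\cdot y)$ is obtained by extending the integral to the whole mass shell and evaluating it in the rest frame of $y$.
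For $y_*$ the result is $O(\beta^{-2})$.
Otherwise $y\cdot y=\lambda^2+2\beta\lambda$, and the multiplier $e^{-y\cdot P}$ decreases with $\lambda$ on $\Gamma_1$.
For all $\lambda>0$ the left-hand side is therefore $\lesssim c(\lambda)$, where
\[
 c(\lambda)=\begin{cases}\min\bigl(E^2,(\beta\lambda)^{-1}\bigr),&\lambda\le1,\\1,&\lambda>1,\end{cases}
 \qquad\int_0^1c(\lambda)\dd\lambda\lesssim\beta^{-1}\log E .
\]

\emph{Step 4: The estimate of $\Q[F]$.}
We treat the two terms in Lemma~\ref{lem:identity}.
A real linear symbol $Y$ satisfies the operator identity $\wick{Y^4}=(Y^2-3v_Y)^2-6v_Y^2$.
By Step~3,
\[
 \EE\int\Phi_{y_*}^4\ge-C\beta^{-4}=-CE^{4/5}.
\]

For the second term apply Lemma~\ref{lem:wick} to $T=\Phi_y\,\partial_tA_y$.
This gives, at each point $x$,
\[
 \EE\abs T^2\ge-2v_{\Phi_y}\norm{\partial_tA_y\psi}^2-2v_{\partial_tA_y}\norm{\Phi_y\psi}^2 .
\]
On $\Gamma_1$ we have $P_0e^{-y\cdot P}\lesssim\jb P/\jb\lambda$.
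So $v_{\partial_tA_y}\lesssim\jb\lambda^{-2}$ by Lemma~\ref{lem:linear}(b).
From $\int\Phi_y^2=2\int\abs{A_y}^2$ and \eqref{eq:linear} we get $\int\norm{\Phi_y\psi}^2\lesssim I_0+c(\lambda)$.
Thus
\[
 -\EE\int\abs T^2\le C\,c(\lambda)\int_{\Gamma_1}P_0^2e^{-2y\cdot P}\norm{\hat\Phi(P)\psi}^2\dd P+C\,\frac{I_0+c(\lambda)}{\jb\lambda^2}.
\]
We integrate this against $\beta\dd\mathbf n\dd\lambda$.
The last term contributes $O(I_0+\log E)$.
By \eqref{eq:mean} and \eqref{eq:F}, the other term contributes at most a multiple of
\[
 \int_{\Gamma_1}\Bigl(\int_0^\infty c(\lambda)P_0e^{-2\lambda P_0}\dd\lambda\Bigr)\norm{\hat\Phi(P)\psi}^2\dd P
 \lesssim\beta^{-1}I_1\log E+I_0 .
\]
By \eqref{eq:I} this is $\lesssim E^{19/20}\log E$.
Hence $\EE\,\Q[F]\ge-CE^{19/20}\log E$, and \eqref{eq:reduction} proves the theorem.
\end{proof}

\section{Self-Adjointness}\label{sec:esa}

In \cite{BLSW} the symbol and its derivative along the oscillator flow are bounded by the oscillator energy, and Nelson's commutator theorem \cite[Thm.~X.37]{RS} applies.
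Here they are bounded only by the square of the energy.
The following version of the commutator theorem asks for the linear bound only in states where $W$ itself is of moderate size.
Its proof combines the cut-off method of Wienholtz \cite{Wi} with the boundedness of second-order Taylor remainders.

\begin{lem}[Commutator Criterion]\label{lem:commutator}
Let $W$ be a hermitian form of order $2$.
Assume that
\[
 \abs{\ip{W'\xi}\xi}\lesssim E\,\bigl(\norm\xi^2+\abs{\ip{W\xi}\xi}\bigr)
 \qquad\text{for all }E\ge2,\ \xi\in\Pi_E\F .
\]
Then $W$ is essentially self-adjoint on $\D$.
\end{lem}

\begin{proof}
Choose a real $\eta\in C_c^\infty((1,2))$ with $\int\eta^2=1$, and put $\chi(r)=\int_r^\infty\eta^2$.
Write $\eta_E=\eta(H/E)$ and $\chi_E=\chi(H/E)$.
By Lemma~\ref{lem:order}, the operators
\[
 R_E=2\Im(W\chi_E)+E^{-1}\eta_EW'\eta_E,\qquad S_E=\Re(W\eta_E^2)-\eta_EW\eta_E
\]
are bounded.
We claim that they are bounded uniformly in $E$.

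Let $\Pi=\Pi_{4E}$.
Lemma~\ref{lem:order} gives $\norm{(1-\Pi)W\Pi_{2E}}\lesssim1$, so it suffices to treat $\Pi R_E\Pi$ and $\Pi S_E\Pi$.
These arise from $\Pi W\Pi$ by applying the functions
\[
 -i\bigl(\chi(r')-\chi(r)-(r-r')\eta(r)\eta(r')\bigr)\qquad\text{and}\qquad\tfrac12\bigl(\eta(r)-\eta(r')\bigr)^2,
\]
where $r$ and $r'$ stand for left and right multiplication by $H/E$.
Both functions vanish to second order on the diagonal.
By Taylor's formula, each agrees near $[0,4]^2$ with $(r-r')^2\theta(r,r')$ for some $\theta\in C_c^\infty(\RR^2)$.
Write $\theta(r,r')=\iint\kappa(s,s')e^{isr+is'r'}\dd s\dd s'$ with a Schwartz function $\kappa$.
The corresponding operator is
\[
 -E^{-2}\iint\kappa(s,s')\,e^{isH/E}\,\Pi W''\Pi\,e^{is'H/E}\dd s\dd s' .
\]
It is uniformly bounded because $W$ has order $2$.
This proves the claim.
As $\Pi_ER_E\Pi_E=\Pi_ES_E\Pi_E=0$, it follows that $R_E$ and $S_E$ tend to zero weakly as $E\to\infty$.

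Now let $W^*\psi=\pm i\psi$ and put $\xi_E=\eta_E\psi\in\Pi_{2E}\F$.
Then $\xi_E\to0$.
The number $\ip{W\eta_E^2\psi}\psi=\ip{\eta_E^2\psi}{\pm i\psi}$ is purely imaginary, so
\[
 \ip{W\xi_E}{\xi_E}=-\ip{S_E\psi}\psi\to0 .
\]
The assumption now gives $E^{-1}\ip{W'\xi_E}{\xi_E}\to0$.
Therefore
\[
 2\ip{\chi_E\psi}\psi=\abs{2\Im\ip{W\chi_E\psi}\psi}
 \le\abs{\ip{R_E\psi}\psi}+E^{-1}\abs{\ip{W'\xi_E}{\xi_E}}\to0 .
\]
The left-hand side tends to $2\norm\psi^2$, so $\psi=0$.
\end{proof}

We can now carry out the classical argument from the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W=\wick{\phi^4}(f)$, and assume first that $f=h^{56}$.
By Young's inequality there is a constant $L$ such that the homogeneous polynomials
\[
 p_\pm(r,r')=r^{56}\pm56\,r^{55}r'+L\,(r')^{56}
\]
are strictly positive away from the origin.
Then $p_\pm^{1/4}$ is homogeneous of degree $14$ and smooth away from the origin, so it belongs to $C^{13}(\RR^2)$.
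For $M\ge1$ put $g_\pm=p_\pm(h,M^{-1}\partial_th)^{1/4}$.
These functions are supported in $\supp h$ and bounded in $C^{13}$ uniformly in $M$.
They satisfy
\[
 Mg_\pm^4=Mf\pm\partial_tf+LM^{-55}(\partial_th)^{56}.
\]
We apply Theorem~\ref{thm:lower} to the left-hand side and Proposition~\ref{prop:crude} to the last term.
In view of \eqref{eq:derivative}, every unit vector $\psi\in\F_E$ satisfies
\[
 \abs{\ip{W'\psi}\psi}\le M\ip{W\psi}\psi+CME^{19/20}\log E+CM^{-55}E^2 .
\]
The choice $M=E^{1/25}$ gives
\begin{equation}\label{eq:final}
 \abs{\ip{W'\psi}\psi}\le E^{1/25}\ip{W\psi}\psi+CE\norm\psi^2 .
\end{equation}
This extends to $\Pi_E\F$ by continuity and homogeneity, and to finite sums of functions $h^{56}$ by addition.
Since $W$ has order $2$, Lemma~\ref{lem:commutator} shows that it is essentially self-adjoint on $\D$.
By Section~\ref{sec:smooth} the same holds on the Wightman domain.
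\end{proof}

\begin{rem}\label{rem:cone}
The bump function $\exp(-1/(1-\abs x^2))$, $\abs x<1$, is admissible because all its roots are smooth.
Next, let $f$ be any real test function and let $\zeta\in C_c^\infty$ be real with $\zeta=1$ on $\supp f$.
For $c>-\min f$ we have
\[
 f+c\,\zeta^{56}=\bigl(\zeta\,(c+f)^{1/56}\bigr)^{56}.
\]
So $f$ is a difference of two admissible functions.
If $f\ge0$, we may let $c\to0$ and obtain $f$ as a limit of admissible functions in $C_c^\infty$.
Essential self-adjointness need not survive either operation.
\end{rem}

\section{Examples and Applications}\label{sec:examples}

Our first example shows that Theorem~\ref{thm:main} does not extend to all Wick powers.
It is a field-theoretic relative of the Toeplitz operator with symbol $\Re z^3$ discussed in \cite{BLSW}.
The proof exhibits a linear observable which obeys a Riccati inequality, as in Kaplan's method for blow-up in non-linear equations \cite{Ka}.

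\begin{ex}\label{ex:cube}
Let $m\geq0$.
Every non-empty open subset of $\RR^4$ contains the support of a real $h\in C_c^\infty$ such that $\wick{\phi^3}(h^{56})$ is not essentially self-adjoint on $\D$, and hence not on the Wightman domain.
\end{ex}

\begin{proof}
\emph{Step 1: The test function.}
For a real $j\in C_c^\infty$ put $X=\phi(j)$.
Then $e^{isX}\phi e^{-isX}=\phi+su$, where
\[
 u(t)=-\int\frac{\sin((t-t')\omega)}\omega\,j(t')\dd t',\qquad\omega=(m^2-\Delta)^{1/2}.
\]
We construct $j$, with arbitrarily small support, such that $u>0$ on $\supp j$.

Let $0<T\le r/4$ and $mT\le1$.
Choose $\gamma\in C_c^\infty(\RR^3;[0,1])$ supported in $\abs{\mathbf x}\le r$ and equal to $1$ for $\abs{\mathbf x}\le r-T/4$.
By the explicit form of the Klein-Gordon kernel, $\omega^{-1}\sin(T\omega)\gamma$ is $T$ times the mean of $\gamma$ over spheres of radius $T$, plus the convolution of $\gamma$ with a function supported in $\abs{\mathbf x}\le T$ and bounded by $m^2/8\pi$.
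For $\abs{\mathbf x}\le r$ the mean is at least $1/4$.
Thus $\omega^{-1}\sin(T\omega)\gamma\ge T/4-m^2T^3/6>0$ there.
For the source $(\delta(t-T)-\delta(t))\gamma(\mathbf x)$ we have $u(0)=u(T)=\omega^{-1}\sin(T\omega)\gamma$.
By continuity, a sufficiently fine mollification in $t$ gives the required $j$.
A translation moves it into the given open set.

Choose a real $h\in C_c^\infty$ with $h=1$ on $\supp j$, supported in the part of the open set where $u>0$.
Put $f=h^{56}$ and
\[
 W=\wick{\phi^3}(f),\qquad Q=\wick{\phi^2}(fu),\qquad Y=\phi(fu^2),\qquad c=\int fu^3 .
\]
On $\D$ we have $i[X,W]=3Q$, $i[X,Q]=2Y$ and $i[X,Y]=c$.

\emph{Step 2: There is $c_1>0$ with $Q\ge c_1X^2-C$ on $\D$.}
We have $fu=g^2$ and $j=gj_1$, where $g=h^{28}\sqrt u$ and $j_1$ belong to $C_c^\infty$.
Let $\psi\in\F_E$ be a unit vector, and let $\Phi$ be $g\phi$ with the modes $\omega>E$ removed.
Put $V=\int j_1\Phi_+$.
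Then $V+V^*$ is $X$ with these modes removed.
Lemma~\ref{lem:linear}(b) gives $\norm{V\Omega}\lesssim1$, and hence $\norm{V^*\Omega}\le\norm{X\Omega}+\norm{V\Omega}\lesssim1$.
By \eqref{eq:linear} and the identity \eqref{eq:square}, which holds for every unit vector in $\F_E$,
\[
 \norm{X\psi}^2\le4\norm{V\psi}^2+C\le4\norm{j_1}_2^2\int\norm{\Phi_+\psi}^2+C\le2\norm{j_1}_2^2\ip{Q\psi}\psi+C .
\]
The constants do not depend on $E$, so the inequality extends to $\D$.

\emph{Step 3: Escape in finite time.}
Let $\eta(r)=\jb r^{-1}$ and $G(r)=\pi/2+\arctan r$.
Then $G>0$ and $G'=\eta^2$.
The operators $e^{isX}$ act on $\D$ with polynomial growth in $s$.
The Fourier transform of $\eta$ is integrable and decays exponentially, and $\arctan r=\int_0^\infty e^{-s}s^{-1}\sin(sr)\dd s$.
Hence $\eta(X)$, $G(X)$ and their derivatives preserve $\D$.
Their commutators with $W$ and $Q$ are given by the Taylor expansions, which terminate.
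Omitting the argument $X$, we obtain
\begin{align*}
 i[W,G]&=-3QG'+3iYG''+cG''',\\
 \eta Q\eta&=QG'-iYG''-c\,\eta\eta'' .
\end{align*}
Together with Step~2 and $\jb r^{-2}\lesssim G(r)$ this yields
\[
 i[W,G]=-3\eta Q\eta+c\,(G'''-3\eta\eta'')\le-3c_1+C_1G
\]
for some $C_1>0$.
Since $G(X)$ is bounded, this inequality between forms extends to the domain of the closure $\overline W$.

Suppose that $\overline W$ is self-adjoint.
The spectrum of $X$ is $\RR$, so there is a unit vector $\psi\in\D$ with $\ip{G\psi}\psi<c_1/C_1$.
The function $z(s)=\ip{Ge^{-is\overline W}\psi}{e^{-is\overline W}\psi}$ satisfies $z'\le-3c_1+C_1z$.
Therefore $z'\le-2c_1$ for all $s\ge0$.
This contradicts $z\ge0$.
\end{proof}

We turn to applications of Theorem~\ref{thm:main}.
It assigns a unique probability distribution to $\wick{\phi^4}(f)$ in every normal state.
It also shows that this observable is local in the strong sense.
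Let $\mathfrak A(O)$ be the von Neumann algebra generated by the operators $e^{i\phi(j)}$ with $j$ real and $\supp j\subset O$, and let $O'$ be the causal complement of $O$.

\begin{ex}
Let $f$ be as in Theorem~\ref{thm:main} and supported in a double cone $O$.
Then the unitary group generated by $\wick{\phi^4}(f)$ lies in $\mathfrak A(O)$.
In particular, two such groups commute if the double cones are spacelike separated.
\end{ex}

\begin{proof}
If $\supp j\subset O'$, then $e^{i\phi(j)}$ preserves $\D$ and commutes there with $\wick{\phi^4}(f)$.
So it commutes with the self-adjoint closure and with its unitary group.
Now use the duality $\mathfrak A(O')'=\mathfrak A(O)$ for double cones \cite{Ar,HL}.
\end{proof}

The last example is the $\phi^4$ Hamiltonian with an interaction that is averaged in time.
It needs no momentum cut-off and no restriction on the size of the coupling.

\begin{ex}
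Let $f$ be as in Theorem~\ref{thm:main} and $W=\wick{\phi^4}(f)$.
Then $H+W$ is essentially self-adjoint on the Wightman domain.
Indeed, $H+W$ has order $2$, its derivative is $W'$, and $W\le H+W$.
So \eqref{eq:final} verifies the assumption of Lemma~\ref{lem:commutator}.
\end{ex}

\section{Outlook}

The test function entered the proof of Theorem~\ref{thm:main} in two ways.
We needed smooth fourth roots in Theorem~\ref{thm:lower}, and we needed $\abs{\partial_tf}$ to be bounded by a power of $f$ close to one.
The classical argument requires less.
Every non-negative test function satisfies $\abs{\partial_tf}^2\lesssim f$, so the classical energy grows at a rate of at most $CW^{1/2}H$.
Our lower bound is too weak to reproduce this estimate, and we leave the following open.

\begin{prob}
Is $\wick{\phi^4}(f)$ essentially self-adjoint for every non-negative $f\in C_c^\infty(\RR^4)$?
\end{prob}

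If $f$ changes sign, the conservation of $W$ no longer controls the size of the field.
We expect counterexamples in that case, but the method of Example~\ref{ex:cube} does not provide them, because the commutator of $\wick{\phi^4}(f)$ with a linear field has no sign.
The powers $n\ge5$ remain open as well.
They grow faster than $H^2$ on coherent states, so Lemma~\ref{lem:commutator} does not apply to them.

\end{document}
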